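# On the critical self-catalytic branching Brownian motions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a self-catalytic branching Brownian motion, Brownian particles on the line branch individually at a constant rate, and in pairs according to their intersection local times. We treat the critical case, where a pair has two children on average, and prove that the system belongs to the Kardar–Parisi–Zhang (KPZ) universality class with all its parameters held fixed. Let $\lambda$ be the growth rate of the mean population and $\kappa$ the variance rate of the pair branching. On survival, the population grows at the exponential rate $(\lambda-\kappa^2/24)^+$. When this rate is positive, the logarithms of the particle counts converge under 1:2:3 scaling to the KPZ fixed point. In particular, the total population has GOE, and local populations have GUE, Tracy–Widom fluctuations. We also prove that large populations converge to the multiplicative stochastic heat equation. These results answer a question and confirm a conjecture of Hou and Sun.

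## 1. Introduction

### 1.1. Motivation

The population size of a supercritical branching Brownian motion is a Galton–Watson process in continuous time. Under a mild moment condition it stays, on survival, within a random constant factor of its mean. The self-catalytic branching Brownian motion (SBBM) adds a second mechanism: two particles in contact may be replaced together by a random number of children. The case of one child goes back to Shiga [Shi88], and the general model was studied by Athreya and Tribe [AT00]. In both works the particles serve as the moment dual of a stochastic reaction-diffusion equation.

If a pair has fewer than two children on average, the interaction is competitive. Barnes, Mytnik and Sun [BMS24] showed that local-time coalescing Brownian motions come down from infinity, and Hou and Sun [HS25] extended this to subcritical SBBMs. In [HS25, Section 1.3.1], Hou and Sun discuss the critical case. They conjecture that the rescaled empirical measure converges to the multiplicative stochastic heat equation (SHE), and they raise the following question.

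> (1.1) *Does the critical SBBM have observables with KPZ fluctuations?*

We prove the conjecture (Theorem 1.2), and we answer (1.1) without tuning any parameter. A critical pair branching has no effect on the mean population. Nevertheless it lowers the almost sure growth rate by an explicit constant, which produces a phase transition (Theorem 1.3). Above the transition, the descendants of a single particle generate the narrow wedge KPZ fixed point (Theorem 1.4). In every phase, dense initial configurations generate the KPZ fixed point with general initial data (Theorem 1.5).

### 1.2. Main results

We use the model and the normalization of [HS25]. Fix $\beta_{\mathrm o}\ge0$, $\beta_{\mathrm c}>0$, and probability laws $(p_k)$ and $(q_k)$ on $\mathbb Z_+$ with $p_1=q_2=0$. The SBBM starts from a finite point measure $\nu$ on $\mathbb R$ and obeys three rules.

- Between branchings, the particles move as independent standard Brownian motions.
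- *Ordinary branching.* At rate $\beta_{\mathrm o}$, each particle is replaced at its position by $k$ particles, with $k$ drawn from $(p_k)$.
- *Catalytic branching.* At rate $\frac12\beta_{\mathrm c}\,dL_t$, each unordered pair is replaced at its common position by $k$ particles, with $k$ drawn from $(q_k)$. For a pair with paths $X,X'$, the intersection local time is $L_t=\lim_{\epsilon\downarrow0}\epsilon^{-1}\int_0^t\mathbf 1\{|X_s-X'_s|\le\epsilon\}\,ds$.

Let $Z_t$ be the point measure of the particles at time $t$, let $(\mathcal F_t)$ be its filtration, and write $Z_t(g)=\int g\,dZ_t$. The rules define the process up to the limit $\tau_\infty$ of the successive branching times $\tau_1<\tau_2<\cdots$.

**Proposition 1.1.** *If $\sum kp_k<\infty$ and $\sum kq_k\le2$, then $\tau_\infty=\infty$ almost surely.*

Except in Sections 2 and 3, we assume throughout that, for some $\eta\in(0,1]$,
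$$\sum_k kq_k=2,\qquad \sum_k k^{1+\eta}p_k+\sum_k k^{2+\eta}q_k<\infty. \tag{1.2}$$
The results depend on the parameters only through
$$\lambda:=\beta_{\mathrm o}\Big(\sum_k kp_k-1\Big),\qquad \kappa:=\frac{\beta_{\mathrm c}}2\sum_k(k-2)^2q_k>0,\qquad \gamma:=\lambda-\frac{\kappa^2}{24}.$$
The relevant SHE, driven by a space-time white noise $\dot W$, is
$$\partial_tz=\tfrac12\partial_x^2z+\lambda z+\sqrt\kappa\,z\,\dot W. \tag{1.3}$$
Let $\mathcal M$ be the space of finite measures on $\mathbb R$ with the weak topology.

**Theorem 1.2.** *Let $Z^{(N)}$ be SBBMs with the same branching parameters, and suppose that $N^{-1}Z_0^{(N)}\to\mu$ in $\mathcal M$. Then $N^{-1}Z^{(N)}$ converges in distribution in $\mathbb D([0,\infty),\mathcal M)$ to the solution of (1.3) with initial value $\mu$.*

We now fix $\nu\ne0$ and let time tend to infinity. Let $\mathcal S=\{Z_t\neq0\text{ for all }t\}$ be the survival event, and put
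$$\omega(t):=t^{1/3}(\log t)^{2/3}.$$
We will see that $\mathbb E[Z_t(\mathbb R)]=\nu(\mathbb R)e^{\lambda t}$. The typical population is much smaller.

**Theorem 1.3.** *Almost surely on $\mathcal S$, as $t\to\infty$,*
$$\log Z_t(\mathbb R)=\begin{cases}O(\log t),&\gamma<0,\\ \gamma t+O(\omega(t)),&\gamma\ge0.\end{cases}$$
*If $\gamma>0$, then $\mathbb P(\mathcal S)>0$.*

For example, take $p_2=1$ and $q_1=q_3=\frac12$. This population never dies out. It grows exponentially if $\beta_{\mathrm o}>\beta_{\mathrm c}^2/96$, and at most polynomially if $\beta_{\mathrm o}<\beta_{\mathrm c}^2/96$.

To describe the fluctuations, let $\mathcal L$ be the directed landscape of [DOV22], and set
$$\sigma_T:=(\kappa^2T/2)^{1/3},\qquad \ell_T:=(2\kappa T^2)^{1/3},\qquad \gamma_v:=\gamma+\frac{v^2}2 .$$
When $\gamma>0$, the number
$$v_0:=\sqrt{2\lambda}-\kappa/\sqrt{12}$$
is positive. The following is our main result.

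**Theorem 1.4.** *Suppose that $\gamma>0$ and $|v|<v_0$. Let $t_1,\dots,t_m>0$, and let $U_1,\dots,U_m$ be non-empty closed intervals, which may be single points or unbounded. Conditionally on $\mathcal S$, as $T\to\infty$,*
$$\left(\frac1{\sigma_T}\Big[\log\int_{vTt_j+\ell_TU_j+[-1,1]}e^{vx}\,Z_{Tt_j}(dx)-\gamma_vTt_j\Big]\right)_{j\le m}\Longrightarrow\Big(\sup_{x\in U_j}\mathcal L(0,0;t_j,x)\Big)_{j\le m}. \tag{1.4}$$

The weight $e^{vx}$ only removes the slope of the density along the ray. Let $\chi_1$ and $\chi_2$ have the GOE and GUE Tracy–Widom laws. Then $\mathcal L(0,0;1,0)$ has the law of $\chi_2$, and $\sup_x\mathcal L(0,0;1,x)$ has the law of $4^{-1/3}\chi_1$ [Joh03, CQR13]. Hence, conditionally on $\mathcal S$,
$$\frac{\log Z_t(\mathbb R)-\gamma t}{\frac12(\kappa^2t)^{1/3}}\Longrightarrow\chi_1,\qquad \frac{\log Z_t([vt-1,vt+1])-(\gamma-v^2/2)t}{(\kappa^2t/2)^{1/3}}\Longrightarrow\chi_2 .$$

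Finally we allow general initial data. Let $\mathfrak f:\mathbb R\to[-\infty,\infty)$ be upper semicontinuous and not identically $-\infty$. A family of measures $(\nu_T)$ *has profile* $\mathfrak f$ if the following two conditions hold.

- For all open $O$ and compact $F$,
$$\liminf_{T\to\infty}\frac{\log\nu_T(\ell_TO)}{\sigma_T}\ge\sup_O\mathfrak f,\qquad \limsup_{T\to\infty}\frac{\log\nu_T(\ell_TF)}{\sigma_T}\le\sup_F\mathfrak f .$$
- For some $C$, all large $T$ and all $x$, we have $\nu_T(\ell_T[x,x+1])\le e^{C\sigma_T(1+|x|)}$.

**Theorem 1.5.** *Let $\gamma$ be arbitrary. Let $t_1,\dots,t_m>0$, and let $U_1,\dots,U_m$ be non-empty compact intervals. Let $Z^{(T)}$ be SBBMs with the same branching parameters such that $(e^{-a_T}Z_0^{(T)})$ has profile $\mathfrak f$, where*
$$\frac{a_T+\min(\gamma,0)\,T\max_jt_j}{\omega(T)}\longrightarrow\infty. \tag{1.5}$$
*Then*
$$\left(\frac{\log Z^{(T)}_{Tt_j}(\ell_TU_j+[-1,1])-a_T-\gamma Tt_j}{\sigma_T}\right)_{j\le m}\Longrightarrow\Big(\sup_{y\in\mathbb R,\;x\in U_j}\big[\mathfrak f(y)+\mathcal L(0,y;t_j,x)\big]\Big)_{j\le m}.$$

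The limit is the KPZ fixed point of [MQR21], in its variational form. This theorem covers the purely catalytic model $\beta_{\mathrm o}=0$.

### 1.3. Perspectives

#### 1.3.1. Discussion of assumptions

We need neither the exponential moments nor the parity condition of [HS25]. The duality itself (Proposition 3.2) holds under the assumptions of Proposition 1.1. This removes the exponential moments from [HS25, Proposition 3.3] in the subcritical case as well.

The speed $v_0$ has a heuristic explanation. Near the edge of the population the particles are sparse and (1.3) does not describe them. The first moment bounds the speed of this edge by $c=\sqrt{2\lambda}$. A colony founded at the space-time point $(s,cs)$ sends about $\exp\{\gamma(T-s)-(vT-cs)^2/(2(T-s))\}$ descendants to $(T,vT)$. For $0\le v<v_0$ this is largest at $s=0$. We do not know whether the range of $v$ can be enlarged.

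For $\gamma\le0$, Theorem 1.3 gives upper bounds only and does not decide survival. Supercritical catalytic branching is not treated here.

#### 1.3.2. KPZ universality

Convergence of a rescaled particle system to the SHE, as in Theorem 1.2, is a form of weak universality; the classical example is [BG97]. Such a result concerns bounded time intervals of the limiting equation. Theorem 1.4 concerns the long-time behaviour of one fixed system with general offspring laws. We use no exact formula for the SBBM and know of none.

The integrable input concerns the SHE alone. The constant $1/24$ and the one-point limit are due to Amir, Corwin and Quastel [ACQ11]. For convergence to the KPZ fixed point see [QS23, Vir20]. We use Wu's convergence to the directed landscape [Wu23] and the tail bounds of Corwin, Ghosal and Hammond [CGH21].

The closest earlier growth result that we know is by Comets and Yoshida [CY11]. They identify the growth rate of a branching random walk in a random environment with a polymer free energy. The SBBM has no environment: its noise is produced by the particles. In physics, pair reactions have been related to multiplicative noise [HT97], and multiplicative noise to the KPZ equation [GMT96].

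#### 1.3.3. Proof strategy: Duality

The SBBM is dual to a nonlinear SPDE whose linearization at zero is (1.3). The idea of comparing a moment duality with a Laplace duality comes from [BMS24, HS25], where the linearization is super-Brownian motion. On the torus, Khoshnevisan, Kim and Mueller [KKM25] approximate decaying solutions of nonlinear SPDEs by the SHE.

The difficulty is that the approximation must last for a time $T\to\infty$. Over such times the moments of the SHE are exponentially larger than its typical values, so errors cannot be propagated in $L^p$.

We therefore use the dual SPDE for only one unit of time. This gives a comparison of Laplace functionals whose error does not grow with the number of particles (Proposition 5.2). We then replace the particle dynamics by the SHE one time step after another, as in Lindeberg's method. The total error is controlled by the *typical* size of a backward solution of the SHE (Proposition 5.4). Applying this estimate on geometrically growing time scales gives Theorem 1.3. That theorem is precise enough to restart the comparison at time $\sqrt T$, which gives Theorem 1.4.

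*Notation.* We write $\mathsf p_t$ for the heat kernel, $P_t$ for the heat semigroup, and $\|\cdot\|_a$ for the norm of $L^a(\Omega)$. Constants $C$ may depend on the branching parameters and on $\eta$, but not on $\nu$ unless we say so.

## 2. Non-explosion

*Proof of Proposition 1.1.* Let $n=\nu(\mathbb R)$. Before $\tau_1$, ordinary branchings occur at total rate $n\beta_{\mathrm o}$, and each changes the population by $\sum kp_k-1$ on average. A catalytic branching changes it by at most $0$ on average. Hence
$$\mathbb E\big[e^{-\lambda(t\wedge\tau_1)}Z_{t\wedge\tau_1}(\mathbb R)\big]\le n+(-\lambda n+\lambda n)\,\mathbb E\int_0^{t\wedge\tau_1}e^{-\lambda s}ds=n.$$
By the strong Markov property, $e^{-\lambda(t\wedge\tau_k)}Z_{t\wedge\tau_k}(\mathbb R)$ is a non-negative supermartingale in $k$, so it converges almost surely. On $\{\tau_\infty\le t\}$, the integers $Z_{\tau_k}(\mathbb R)$ therefore converge. But $p_1=q_2=0$, so consecutive terms differ. Thus $\mathbb P(\tau_\infty\le t)=0$. ∎

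## 3. The dual SPDEs

In this section we assume only that $\sum kp_k<\infty$ and $\sum kq_k\le2$. Following [HS25], define for $z\in[0,2]$
$$\Phi(z)=\beta_{\mathrm o}\Big(\sum_kp_k(1-z)^k-(1-z)\Big),\qquad \Psi(z)=\beta_{\mathrm c}\Big(\sum_kq_k(1-z)^k-(1-z)^2\Big),$$
and let $z^*=\inf\{z\in[1,2]:\Psi(z)=0\}$. The next lemma is proved in Appendix A.

**Lemma 3.1.** *We have $z^*\in[1,2]$, $\Psi\ge0$ on $[0,z^*]$, and $\Phi(0)=\Psi(0)=\Psi(z^*)=0\le\Phi(z^*)$. Under (1.2),*
$$|\Phi(z)+\lambda z|+\big|\sqrt{\Psi(z)}-\sqrt\kappa\,z\big|\le Cz^{1+\eta},\qquad z\in[0,z^*]. \tag{3.1}$$

The dual equation is
$$\partial_tu=\tfrac12\partial_x^2u-\Phi(u)+\sqrt{\Psi(u)}\,\dot W. \tag{3.2}$$
Its drift is Lipschitz and does not point out of $[0,z^*]$. Its noise coefficient is continuous and vanishes at both ends. So, for every continuous $u_0:\mathbb R\to[0,z^*]$, it has a jointly continuous mild solution with values in $[0,z^*]$ on some stochastic basis; see [Shi94, Theorem 2.6] and [HS25, Lemma 3.2]. We take any such solution.

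The following identity is that of [Shi88, AT00]. The hypotheses in [AT00] are stronger than ours, so we give a proof.

**Proposition 3.2.** *For $\nu=\sum_{i=1}^n\delta_{x_i}$ and $t\ge0$,*
$$\mathbb E\prod_{i=1}^n(1-u_t(x_i))=\mathbb E_\nu\prod_{x}(1-u_0(x))^{Z_t(\{x\})}.$$

*Proof.* Put $w=1-u\in[-1,1]$. For a finite list $\mathbf x$, let $\phi_t(\mathbf x)=\mathbb E\prod_iw_t(x_i)$. This function is continuous and bounded by $1$.

*Step 1.* Fix $t$. By the mild form of (3.2), for $r\in[0,t]$,
$$N^i_r:=P_{t-r}w_r(x_i)=P_tw_0(x_i)+\int_0^rP_{t-a}\Phi(u_a)(x_i)\,da-\int_0^r\!\!\int\mathsf p_{t-a}(x_i-y)\sqrt{\Psi(u_a(y))}\,W(da\,dy).$$
These are bounded continuous semimartingales. Apply Itô's formula to $\prod_iN^i$, take expectations, and write $s=t-r$:
$$\begin{aligned}\phi_t(\mathbf x)={}&\prod_iP_tw_0(x_i)+\sum_i\int_0^t\mathbb E\Big[P_s\Phi(u_{t-s})(x_i)\prod_{l\ne i}P_sw_{t-s}(x_l)\Big]ds\\&+\sum_{i<j}\int_0^t\!\!\int\mathsf p_s(x_i-y)\,\mathsf p_s(x_j-y)\,\mathbb E\Big[\Psi(u_{t-s}(y))\prod_{l\ne i,j}P_sw_{t-s}(x_l)\Big]dy\,ds.\end{aligned} \tag{3.3}$$

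*Step 2.* Let $\mathbf B$ consist of $n$ independent Brownian motions started from $\mathbf x$, with intersection local times $L^{ij}$ and expectation $\mathbf E$. Let $\mathbf B^{i,k}$ be the list in which $B^i$ is replaced by $k$ copies of itself. Let $\mathbf B^{ij,k}$ be the list in which $B^i$ and $B^j$ are replaced by $k$ copies of $B^i$. Define
$$\Lambda_s=n\beta_{\mathrm o}s+\frac{\beta_{\mathrm c}}2\sum_{i<j}L^{ij}_s,$$
$$dJ_s=\beta_{\mathrm o}\sum_{i,k}p_k\,\phi_{t-s}(\mathbf B_s^{i,k})\,ds+\frac{\beta_{\mathrm c}}2\sum_{i<j}\sum_kq_k\,\phi_{t-s}(\mathbf B^{ij,k}_s)\,dL_s^{ij}.$$
For bounded continuous $F$, the occupation formula gives
$$\tfrac12\,\mathbf E\int_0^tF(s,B^i_s)\,dL_s^{ij}=\int_0^t\!\!\int\mathsf p_s(x_i-y)\,\mathsf p_s(x_j-y)F(s,y)\,dy\,ds.$$
Expanding $\Phi$ and $\Psi$ in powers of $w$, we see that (3.3) says
$$\phi_t(\mathbf x)=\mathbf E\Big[\phi_0(\mathbf B_t)+J_t-\int_0^t\phi_{t-s}(\mathbf B_s)\,d\Lambda_s\Big].$$
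This holds for all $t$ and $\mathbf x$. By the Markov property,
$$M_s=\phi_{t-s}(\mathbf B_s)+J_s-\int_0^s\phi_{t-r}(\mathbf B_r)\,d\Lambda_r$$
is a continuous square-integrable martingale on $[0,t]$. The integral $\int_0^te^{-\Lambda_s}dM_s$ has mean zero, so
$$\phi_t(\mathbf x)=\mathbf E\Big[e^{-\Lambda_t}\phi_0(\mathbf B_t)+\int_0^te^{-\Lambda_s}dJ_s\Big]=\mathbb E_\nu\big[\phi_{t-t\wedge\tau_1}(Z_{t\wedge\tau_1})\big].$$
The second equality is the definition of the first branching, whose cumulative hazard is $\Lambda$.

*Step 3.* By the strong Markov property, the same identity holds with $\tau_k$ in place of $\tau_1$. Let $k\to\infty$, using $|\phi|\le1$ and Proposition 1.1. ∎

## 4. Probabilistic estimates for the linear equation

Let $\mathcal K(s,y;t,x)$, $s<t$, be the fundamental solution of (1.3). Define $R$ by
$$\mathcal K(s,y;t,x)=\mathsf p_{t-s}(x-y)\exp\{\gamma(t-s)+R(s,y;t,x)\},$$
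and write $R_t(y,x)=R(0,y;t,x)$.

We use five known facts. The case of general $\kappa$ follows from the case $\kappa=1$ by the scaling $(t,x)\mapsto(\kappa^2t,\kappa x)$. Facts (K1)–(K3) are in [AJRS22, Sections 1 and 2].

**(K1)** The field $\mathcal K$ is continuous and positive, satisfies the Chapman–Kolmogorov equation, and is independent over disjoint time intervals. If $\mu$ is finite or has a bounded density, then $\int\mu(dy)\mathcal K(0,y;t,x)$ is the continuous solution of (1.3) started from $\mu$. The ratio $\mathcal K(0,y;t,x)/(e^{\lambda t}\mathsf p_t(x-y))$ has mean one, and its second moment is bounded when $t$ is bounded.

**(K2)** The law of $\mathcal K$ is invariant under space-time translations. For each $v$, it is also the law of the field
$$e^{v(x-y)+v^2(t-s)/2}\,\mathcal K(s,y+vs;t,x+vt).$$
For fixed $s<t$, it is invariant under exchanging $x$ and $y$. In particular, $R_t(y,x)$ is stationary under separate shifts of $y$ and $x$.

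**(K3)** For fixed times, $\mathcal K(y,x)\mathcal K(y',x')\ge\mathcal K(y,x')\mathcal K(y',x)$ whenever $y\le y'$ and $x\le x'$.

**(K4)** For $t\ge1$ and $a\ge0$,
$$\mathbb P\Big(\sup_{0\le x\le t^{2/3}}|R_t(0,x)|\ge at^{1/3}\Big)\le Ce^{-a^{3/2}/C}.$$
This combines Theorem 1.3 and Propositions 2.11 and 2.12 of [CGH21], as collected in [DZ22, Proposition 2.1].

**(K5)** As $T\to\infty$, in distribution and locally uniformly on $\{s<t\}$,
$$\sigma_T^{-1}\big[\log\mathcal K(Ts,\ell_Ty;Tt,\ell_Tx)-\gamma T(t-s)\big]\Longrightarrow\mathcal L(s,y;t,x).$$
This is [Wu23, Theorem 1.6].

A standard use of (K3) extends (K4) to both endpoints.

**Lemma 4.1.** *For $t\ge1$, $a\ge0$, and every square $Q\subset\mathbb R^2$ of side $t^{2/3}$ parallel to the axes,*
$$\mathbb P\Big(\sup_Q|R_t|\ge at^{1/3}\Big)\le Ce^{-a^{3/2}/C}.$$

*Proof.* By (K2) we may take $Q=[0,d]^2$ with $d=t^{2/3}$. Apply (K3) twice. The heat kernels contribute at most $d^2/t=t^{1/3}$ to each inequality, so on $Q$
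$$R_t(0,x)+R_t(y,0)-R_t(0,0)-t^{1/3}\le R_t(y,x)\le R_t(0,x)+R_t(y,d)-R_t(0,d)+t^{1/3}.$$
By (K2), the bound (K4) applies to the supremum of each term. ∎

**Lemma 4.2.** *There is a constant $A_1$ such that the following holds for all large $T$. Let $s_0<\dots<s_n$ be points of $[0,T]$ with gaps at least $1$. There is an event $\mathcal G$ with $\mathbb P(\mathcal G^c)\le T^{-4}$ on which, for all $i<k$, $t=s_k-s_i$ and $|x|\le T^2$:*

*(a) $|R(s_i,y;s_k,x)|\le A_1t^{1/3}(\log T)^{2/3}$ for all $|y|\le T^3$;*

*(b) $\mathcal K(s_i,y;s_k,x)\le\exp\{\gamma_vt+v(y-x)+A_1t^{1/3}(\log T)^{2/3}\}$ for all $y\in\mathbb R$ and $|v|\le\sqrt{2|\lambda|}$.*

*Proof.* Let $\mathcal G$ be the event that, for all $i<k$ and $(j,l)\in\mathbb Z^2$,
$$|R(s_i,\cdot\,;s_k,\cdot)|\le a\,t^{1/3}\log^{2/3}(T+|j|+|l|)\quad\text{on }[j,j+1]\times[l,l+1].$$
By Lemma 4.1, for a large constant $a$, each condition fails with probability at most $C(T+|j|+|l|)^{-10}$. Hence $\mathbb P(\mathcal G^c)\le CT^{-6}$, and (a) holds on $\mathcal G$ with $A_1=4a$.

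For (b), use
$$\log\mathsf p_t(x-y)\le\frac{v^2t}2+v(y-x)-\frac{(x-y-vt)^2}{2t}.$$
If $|y|\le T^3$, drop the last term and apply (a). If $|y|>T^3$, then on $\mathcal G$ and for large $T$,
$$R\le aT^{1/3}\log^{2/3}(2|y|)\le|y|\le(x-y-vt)^2/(2t).\qquad∎$$

## 5. Comparison of Laplace functionals

### 5.1. One time step

For $a\ge0$ put
$$\rho(a):=a\,(1\wedge a)^\eta .$$
We need two elementary estimates, both proved in Appendix A. The first is a weighted moment bound of the type used by Chen and Dalang [CD15].

**Lemma 5.1.** *(i) Let $f\ge0$ on $\mathbb R$ and $F\ge0$ on $(0,h]\times\mathbb R$ be bounded and measurable. Suppose that*
$$F_t(x)\le P_tf(x)+C_0\int_0^tP_{t-s}F_s(x)\,ds+C_0\Big(\int_0^t\!\!\int\mathsf p_{t-s}(x-y)^2F_s(y)^2\,dy\,ds\Big)^{1/2}.$$
*Then $F_t\le C(C_0,h)P_tf$ for $t\le h$.*

*(ii) Let $u_1,\dots,u_n\in[0,2]$ and $Y\ge0$, and put $D=|\sum u_i-Y|+\sum u_i^2$. Then*
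$$\Big|\prod_i(1-u_i)-e^{-Y}\Big|\le\frac{5D}{1+Y}.$$

**Proposition 5.2.** *Let $h>0$, let $\nu$ be a finite point measure, and let $g\ge0$ be a Borel function with $\nu(P_hg)<\infty$. Put $Y=\iint\nu(dy)\mathcal K(0,y;h,x)g(x)\,dx$. Then*
$$\big|\mathbb E_\nu e^{-Z_h(g)}-\mathbb Ee^{-Y}\big|\le C(h)\,\nu(P_h\rho(g)). \tag{5.1}$$
*For $h\in[1,2]$, moreover,*
$$\big|\mathbb E_\nu e^{-Z_h(g)}-\mathbb Ee^{-Y}\big|\le C\,\frac{\nu(P_h\rho(g))}{1+\nu(P_hg)}. \tag{5.2}$$
*Finally,*
$$\mathbb E_\nu[Z_h(g)]=e^{\lambda h}\nu(P_hg). \tag{5.3}$$

*Proof.* In Steps 1 and 2, assume that $g$ is bounded and continuous. Let $u$ solve (3.2) with $u_0=1-e^{-g}$. Let $\tilde u$ solve (1.3) with the same noise and $\tilde u_0=g$. Constants may depend on an upper bound for $h$.

*Step 1.* By (3.1), $|\Phi(u)|+\sqrt{\Psi(u)}\le Cu$. The Burkholder–Davis–Gundy and Minkowski inequalities show that $F_t(x)=\|u_t(x)\|_4$ satisfies the hypothesis of Lemma 5.1(i) with $f=u_0$. Hence $\|u_t(x)\|_4\le CP_tu_0(x)$.

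Since $u_0\le1\wedge g$, Jensen's inequality gives
$$\|u_t(x)^{1+\eta}\|_2+\|u_t(x)^2\|_2\le CP_t\big(u_0^{1+\eta}\big)(x)\le CP_t\rho(g)(x). \tag{5.4}$$

Let $d=u-\tilde u$. Then $|d_0|\le\rho(g)$. By (3.1), the drift and the noise coefficient of $d$ are both bounded in absolute value by $C(|d|+u^{1+\eta})$. By (5.4), Lemma 5.1(i) applies to $F_t(x)=\|d_t(x)\|_2+P_t\rho(g)(x)$ with $f=2\rho(g)$. Therefore
$$\|u_h(x)-\tilde u_h(x)\|_2\le CP_h\rho(g)(x). \tag{5.5}$$

*Step 2.* Write $\nu=\sum\delta_{x_i}$. By (K1) and (K2), $Y$ has the law of $\nu(\tilde u_h)$, so we may take $Y=\nu(\tilde u_h)$. Proposition 3.2 and Lemma 5.1(ii) give
$$\big|\mathbb E_\nu e^{-Z_h(g)}-\mathbb Ee^{-Y}\big|\le5\,\|D\|_2\,\|(1+Y)^{-1}\|_2,\qquad D=|\nu(u_h-\tilde u_h)|+\nu(u_h^2).$$
By (5.4) and (5.5), $\|D\|_2\le C\nu(P_h\rho(g))$. This proves (5.1).

Now let $h\in[1,2]$ and $S=\nu(P_hg)>0$. The ratio $Y/S$ is an average of the variables $e^{\gamma h+R_h(y,x)}$ under a deterministic probability measure. By Jensen's inequality and Lemma 4.1,
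$$\mathbb E[(Y/S)^{-2}]\le C\,\mathbb E[e^{-2R_h(0,0)}]\le C.$$
So $\|(1+Y)^{-1}\|_2\le\min(1,C/S)$, which proves (5.2).

*Step 3.* Apply (5.1) to $\epsilon g$, divide by $\epsilon$, and let $\epsilon\downarrow0$. This gives (5.3) for bounded continuous $g$, and hence for all Borel $g\ge0$.

In particular, the mean measure of $Z_h$ is absolutely continuous. So (5.1) and (5.2) are preserved under bounded almost everywhere convergence of $g$, and they extend to bounded Borel functions. Monotone convergence gives the general case. ∎

By (5.3) and the Markov property, $e^{-\lambda t}Z_t(\mathbb R)$ is a martingale.

### 5.2. Many time steps

From now on, $\mathcal K$ is independent of $Z$. Fix times $t_1,\dots,t_m>r\ge0$ and bounded Borel functions $g_1,\dots,g_m\ge0$. Define the backward solution
$$G_s(y):=\sum_{j:\,t_j=s}g_j(y)+\sum_{j:\,t_j>s}\int\mathcal K(s,y;t_j,x)g_j(x)\,dx,$$
and the comparison error
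$$\Delta_r:=\mathbb E\Big[e^{-\sum_jZ_{t_j}(g_j)}\,\Big|\,\mathcal F_r\Big]-\mathbb E\Big[e^{-Z_r(G_r)}\,\Big|\,\mathcal F_r\Big].$$

**Lemma 5.3.** *Let $r=s_0<\dots<s_n=\max_jt_j$ be a grid containing every $t_j$, and put $h_k=s_k-s_{k-1}$. Then*
$$\mathbb E|\Delta_r|\le\sum_{k=1}^nC(h_k)\,\mathbb E\big[Z_{s_{k-1}}(P_{h_k}\rho(G_{s_k}))\big]. \tag{5.6}$$
*If all $h_k$ lie in $[1,2]$, then*
$$\mathbb E|\Delta_r|\le C\sum_{k=1}^n\mathbb E\left[\frac{Z_{s_{k-1}}(P_{h_k}\rho(G_{s_k}))}{1+Z_{s_{k-1}}(P_{h_k}G_{s_k})}\right]. \tag{5.7}$$

*Proof.* Put
$$E_k=\exp\Big\{-\sum_{t_j<s_k}Z_{t_j}(g_j)-Z_{s_k}(G_{s_k})\Big\},$$
so that $\Delta_r=\sum_k\mathbb E[E_k-E_{k-1}\mid\mathcal F_r]$. By the Chapman–Kolmogorov equation, $E_k-E_{k-1}$ equals
$$e^{-\sum_{t_j\le s_{k-1}}Z_{t_j}(g_j)}\Big(e^{-Z_{s_k}(G_{s_k})}-e^{-\iint Z_{s_{k-1}}(dy)\,\mathcal K(s_{k-1},y;s_k,x)\,G_{s_k}(x)\,dx}\Big).$$
The function $G_{s_k}$ is independent of $Z$ and of $\mathcal K(s_{k-1},\cdot\,;s_k,\cdot)$. Condition on it and on $\mathcal F_{s_{k-1}}$. Then apply Proposition 5.2 with $\nu=Z_{s_{k-1}}$ and $g=G_{s_k}$. ∎

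Each ratio in (5.7) is at most $1$. We can therefore discard the rare event on which $G$ is large, even though that event dominates the moments of $G$.

When $\gamma>0$ and $0\le v<v_0$, we write
$$c:=\sqrt{2\lambda},\qquad \epsilon_v:=\gamma_v-cv=\frac{(c-v)^2}2-\frac{\kappa^2}{24}>0.$$

**Proposition 5.4.** *There is a constant $A$ such that the following holds for each $m$ and all large $T$. Suppose that $r,t_1,\dots,t_m\le T$, that distinct times among these are at least $1$ apart, and that each $g_j$ vanishes outside $[-T^2,T^2]$.*

*(i) Suppose that $r=0$ and, for each $j$,*
$$\log g_j\le-\max_{0\le s\le t_j}\big(\gamma s+As^{1/3}(\log T)^{2/3}\big)-A\log T.$$
*Then $|\Delta_0|\le CT^{-3}$ for every $\nu$. Also, $G_0\le T^{-4}$ everywhere with probability at least $1-T^{-4}$.*

*(ii) Suppose that $\gamma>0$, $0\le v<v_0$ and, for each $j$,*
$$\log g_j(x)\le vx-\gamma_vt_j+\epsilon_vr-A\omega(T).$$
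*Then $\mathbb E_\nu|\Delta_r|\le CT^{-3}(1+\nu(e^{c\,\cdot}))$. Also, $G_r(y)\le T^{-4}e^{v(y-cr)}$ for all $y$ with probability at least $1-T^{-4}$.*

*Proof.* Choose a grid as in Lemma 5.3 with gaps in $[1,2]$. It has at most $T$ steps. Let $\mathcal G$ be the event of Lemma 4.2 for this grid. Put $\delta=T^{-4/\eta}\le T^{-4}$ and $A=A_1+3+4/\eta$.

(i) By Lemma 4.2(b) with $v=0$, on $\mathcal G$ we have $G_s\le2mT^{2-A}\le\delta$ at every grid time $s$. Hence $\rho(G_s)\le\delta^\eta G_s$. Each term of (5.7) is then at most $\mathbb P(\mathcal G^c)+\delta^\eta\le2T^{-4}$.

(ii) By Lemma 4.2(b), on $\mathcal G$ and at every grid time $s\ge r$,
$$G_s(y)\le2mT^2e^{(A_1-A)\omega(T)}e^{vy-\gamma_vs+\epsilon_vr}\le\delta\,e^{v(y-cs)}.$$
So $G_s(y)>\delta$ forces $y>cs$. Since $v\le c$, it follows that
$$\rho(G_s(y))\le\delta^\eta G_s(y)+\delta\,e^{c(y-cs)}.$$
By (5.3) and $c^2/2=\lambda$,
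$$\mathbb E_\nu\big[Z_{s_{k-1}}(P_{h_k}e^{c(\cdot-cs_k)})\big]=e^{\lambda s_{k-1}-c^2s_k/2}\,\nu(e^{c\,\cdot})\le\nu(e^{c\,\cdot}).$$
Each term of (5.7) is therefore at most $2T^{-4}+\delta\,\nu(e^{c\,\cdot})$. ∎

## 6. Large populations: Proof of Theorem 1.2

Write $X^N=N^{-1}Z^{(N)}$ and $z_t(dx)=\int\mu(dy)\mathcal K(0,y;t,x)\,dx$.

*Step 1: finite-dimensional distributions.* Fix $0<t_1<\dots<t_m$ and bounded continuous $g_j\ge0$. Let $G$ be the associated backward solution. By (K1) and Minkowski's inequality, $\sup_y\mathbb E[G_s(y)^2]<\infty$ for each $s$.

Apply (5.6) to the functions $g_j/N$, with the grid $0,t_1,\dots,t_m$. We have $\rho(G/N)\le(G/N)^{1+\eta}$, and the mean population is $O(N)$ by (5.3). Hence
$$\mathbb E\,e^{-\sum_jX^N_{t_j}(g_j)}=\mathbb E\,e^{-X_0^N(G_0)}+O(N^{-\eta}).$$
The map $y\mapsto G_0(y)\in L^1(\Omega)$ is bounded and continuous. So $X_0^N(G_0)$ converges in $L^1$ to $\mu(G_0)=\sum_jz_{t_j}(g_j)$. This gives joint convergence in distribution of the integrals of bounded continuous functions.

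*Step 2: tightness of test functions.* Let $f(x)=\cos(\vartheta x)$ or $\sin(\vartheta x)$. By (5.3), $e^{(\vartheta^2/2-\lambda)t}X^N_t(f)$ is a martingale. For each $t$ it is uniformly integrable in $N$, because $X^N_t(\mathbb R)$ converges in distribution to $z_t(\mathbb R)$ and the means converge. Its limit is a constant plus a stochastic integral against $W$, and so is continuous.

Aldous [Ald89, Proposition 1.2] proved that martingales which are uniformly integrable at each time, and whose finite-dimensional distributions converge to those of a continuous process, converge in the Skorokhod topology. Hence $X^N(f)$ is tight with continuous limits. The same is then true for every trigonometric polynomial $f$.

*Step 3: compact containment.* Fix $h>0$, and let $f_L=\mathbf 1_{\{|x|\ge L\}}$ for $L\ge0$. The process $e^{-\lambda t}X^N_t(P_{h-t}f_L)$, $t\le h$, is a non-negative martingale, and $P_sf_L\ge f_L/2$. So
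$$\mathbb P\Big(\sup_{t\le h}X^N_t(f_L)>a\Big)\le C(h)\,a^{-1}X_0^N(P_hf_L).$$
The right side tends to zero uniformly in $N$, both as $L\to\infty$ with $a$ fixed and as $a\to\infty$ with $L=0$. This is compact containment in $\mathcal M$.

Trigonometric polynomials separate the points of $\mathcal M$ and are closed under addition. By Jakubowski's criterion [Jak86, Theorem 3.1], Steps 2 and 3 give tightness. Step 1 identifies the limit. ∎

## 7. Growth rate: Proof of Theorem 1.3

We prove bounds along rays, which are needed again in Section 8.

**Lemma 7.1.** *Almost surely, the following hold for all large integers $n$.*

*(i) $Z_n$ is carried by $[-Cn,Cn]$.*

*(ii) $\log Z_n(\mathbb R)\le\max_{0\le s\le n}\big(\gamma s+As^{1/3}(\log n)^{2/3}\big)+A\log n$.*

*(iii) If $\gamma>0$ and $v\in[0,v_0)$ is fixed, then $\log Z_n(e^{v\,\cdot})\le\gamma_vn+A\omega(n)$.*

*Proof.* Part (i) follows from (5.3), the Gaussian tail bound and the Borel–Cantelli lemma.

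For (ii) and (iii), take $m=1$, $r=0$ and $T=t_1=n$. Let $g$ be the largest function allowed in Proposition 5.4(i) or (ii), respectively. In both cases
$$\mathbb E\big[1-e^{-Z_n(g)}\big]\le|\Delta_0|+\mathbb E[1\wedge\nu(G_0)]\le C(\nu)\,n^{-3}.$$
So $Z_n(g)\le1$ for all large $n$, almost surely. By (i), the restriction of $g$ to $[-n^2,n^2]$ eventually has no effect. ∎

The SBBM is not monotone in its initial configuration, so the next two lemmas must be uniform over the surrounding particles.

**Lemma 7.2.** *Suppose that $\lambda>0$, and let $N\in\mathbb N$. Let $\tau^*$ be the first integer time at which some closed unit interval contains at least $N$ particles. Then $\mathbb P(\tau^*<\infty)>0$, and $\tau^*<\infty$ almost surely on $\mathcal S$.*

*Proof.* Let $I=[0,1]$, and choose an integer $n$ with $e^{\lambda n}P_n\mathbf 1_I(0)\ge3N$. By the Markov property, it suffices to bound $\mathbb P_\nu(\tau^*\le n)$ away from zero, uniformly over $\nu\ne0$. We may assume that $\nu$ has an atom at $0$ and fewer than $N$ atoms in each closed unit interval.

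Then $S=\nu(P_n\mathbf 1_I)$ satisfies $3Ne^{-\lambda n}\le S\le C(n,N)$. By (K1), the variable $Y=\int\nu(dy)\int_I\mathcal K(0,y;n,x)\,dx$ has $\mathbb EY\ge3N$ and $\mathbb EY^2\le C(n,N)$. Apply (5.1) with $g=\epsilon\mathbf 1_I$, where $\epsilon\le1$:
$$\epsilon N+\mathbb P_\nu(Z_n(I)\ge N)\ge\mathbb E_\nu\big[1-e^{-\epsilon Z_n(I)}\big]\ge3N\epsilon-C(n,N)\,\epsilon^{1+\eta}.$$
For a small $\epsilon=\epsilon(n,N)$, this gives $\mathbb P_\nu(Z_n(I)\ge N)\ge N\epsilon$. ∎

For the next two results, suppose that $\gamma>0$ and fix $v\in[0,v_0)$. Put
$$\hat\gamma=\gamma-v^2/2,\qquad b_0=1/(1+v^2),\qquad I_y=[y,y+1].$$
Since $v_0<\sqrt{2\gamma}$, we have $\hat\gamma>0$.

**Lemma 7.3.** *There is a constant $A_2$ such that, for all large $M$, all $s\in[1,b_0M]$, and all $\nu$ and $y$ with $\nu(I_y)\ge e^M$,*
$$\mathbb P_\nu\big(\log Z_s(I_{y+vs})<M+\hat\gamma s-A_2\omega(M)\big)\le CM^{-3}.$$

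*Proof.* By translation, take $y=0$. Let $A_2=A_1+2$ and
$$g=\exp\{-M-\hat\gamma s+A_2\omega(M)\}\,\mathbf 1_{I_{vs}}.$$
Since $-M-\hat\gamma s+\gamma s\le-M/2$, Proposition 5.4(i) applies with $T=M$. Thus $|\Delta_0|\le CM^{-3}$.

On the event of Lemma 4.2, for $y'\in I_0$ and $x\in I_{vs}$,
$$\log\mathcal K(0,y';s,x)\ge\gamma s-A_1\omega(M)-\frac{(vs+1)^2}{2s}-\frac12\log(2\pi s)\ge\hat\gamma s-(A_1+1)\omega(M).$$
On that event, therefore, $\nu(G_0)\ge e^{\omega(M)}$. It follows that $\mathbb E_\nu e^{-Z_s(g)}\le CM^{-3}$, and so $\mathbb P_\nu(Z_s(g)\le1)\le CM^{-3}$. ∎

**Proposition 7.4.** *We have $\mathbb P(\mathcal S)>0$. There is a deterministic $A_3$ such that, almost surely on $\mathcal S$,*
$$\log Z_n(e^{v\,\cdot})\ge\gamma_vn-A_3\omega(n)\quad\text{for all large integers }n.$$

*Proof.* *Step 1.* Suppose first that $\nu(I_y)\ge e^M$ with $M$ large. Starting from $M_0=M$ and $n_0=0$, define
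$$s_k=\lfloor b_0M_k\rfloor,\qquad M_{k+1}=M_k+\hat\gamma s_k-A_2\omega(M_k),\qquad n_{k+1}=n_k+s_k.$$
Then $M_{k+1}\ge(1+\hat\gamma b_0/2)M_k$.

Apply Lemma 7.3 at the times $n_k$ in succession, each time for all integers $s\in[1,s_k]$. The total failure probability is at most $C\sum_kM_k^{-2}\le CM^{-2}$. Outside the failure event,
$$\log Z_{n_k+s}\big(I_{y+v(n_k+s)}\big)\ge M_k+\hat\gamma s-A_2\omega(M_k)>0$$
for all such $k$ and $s$. In particular, the population survives.

We have $M_k=M+\hat\gamma n_k-A_2\sum_{i<k}\omega(M_i)$. Geometric growth gives $\sum_{i\le k}\omega(M_i)\le C\omega(M_k)$. Hence, with probability at least $1-CM^{-2}$,
$$\log Z_n(I_{y+vn})\ge M+\hat\gamma n-C\omega(M+\hat\gamma n)\qquad\text{for all }n\ge1, \tag{7.1}$$
where $C$ does not depend on $M$.

*Step 2.* For general $\nu\neq0$, take $N=\lceil e^M\rceil$ in Lemma 7.2 and apply Step 1 at time $\tau^*$. This shows that $\mathbb P(\mathcal S)>0$.

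Since $\hat\gamma+v^2=\gamma_v$, the bound (7.1) implies the asserted one. The random shifts in time and space contribute only a random additive constant. So the asserted bound holds on $\mathcal S$ outside an event of probability at most $CM^{-2}$, with $A_3$ independent of $M$. Let $M\to\infty$. ∎

*Proof of Theorem 1.3.* The right side of Lemma 7.1(ii) is $O(\log n)$ if $\gamma<0$, and $\gamma n+O(\omega(n))$ if $\gamma\ge0$. The lower bound is trivial on $\mathcal S$ when $\gamma\le0$. When $\gamma>0$, it is Proposition 7.4 with $v=0$. This proves the theorem along the integers.

For real times, let $V_t=e^{-\lambda t}Z_t(\mathbb R)$, which is a non-negative martingale. Optional stopping gives, for every $L>0$,
$$\mathbb P\Big(\sup_{[n,n+1]}V>n^2V_n\Big)\le n^{-2},\qquad \mathbb P\Big(\inf_{[n,n+1]}V<L,\ V_{n+1}>n^2L\Big)\le n^{-2}.$$
When $\gamma>0$, take $L=n^{-2}\exp\{(\gamma-\lambda)(n+1)-(A_3+1)\omega(n+1)\}$. By the Borel–Cantelli lemma, both bounds extend to real times with an additional error $O(\log t)$. ∎

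## 8. KPZ fluctuations: Proof of Theorems 1.4 and 1.5

For $x\in[-\infty,\infty)^m$, let
$$\Pi_T(x)=\exp\Big(-\sum_je^{\sigma_Tx_j}\Big).$$
For each $\epsilon>0$, uniformly in $x$,
$$\mathbf 1\{\max_jx_j\le-\epsilon\}-o(1)\le\Pi_T(x)\le\mathbf 1\{\max_jx_j\le\epsilon\}+o(1).$$
Hence, for an $\mathbb R^m$-valued random vector $\zeta$ with distribution function $F$,
$$\xi^T\Rightarrow\zeta\quad\text{if and only if}\quad\mathbb E\,\Pi_T(\xi^T-b)\to F(b)\ \text{ at every continuity point }b\text{ of }F. \tag{8.1}$$

Put
$$B^T_j=(\ell_TU_j+[-1,1])\cap[-T^2/2,T^2/2].$$
Lebesgue measure on $B_j^T$ has the profile that equals $0$ on $U_j$ and $-\infty$ elsewhere. We first treat the linear equation.

**Lemma 8.1.** *Let $(\nu_T)$ have profile $\mathfrak f$, and let $t_j^T\to t_j>0$. Suppose either that every $U_j$ is bounded, or that $\nu_T$ is carried by $[-\ell_T,\ell_T]$ for large $T$. Define*
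$$\zeta_j^T=\frac1{\sigma_T}\Big[\log\int\nu_T(dy)\int_{B_j^T}\mathcal K(0,y;Tt_j^T,x)\,dx-\gamma Tt_j^T\Big].$$
*Then, jointly in $j$,*
$$\zeta_j^T\Longrightarrow\zeta_j:=\sup_{y\in\mathbb R,\;x\in U_j}\big[\mathfrak f(y)+\mathcal L(0,y;t_j,x)\big]\in\mathbb R.$$

*Proof.* Let
$$H_j^T(y,x)=\sigma_T^{-1}\big[\log\mathcal K(0,\ell_Ty;Tt_j^T,\ell_Tx)-\gamma Tt_j^T\big].$$
Note that $\ell_T^2=2T\sigma_T$. Lemma 4.1 and a union bound over unit squares in $(y,x)$ give a tight family $(\Xi_T)$ such that, for all $j,x,y$,
$$H_j^T(y,x)\le\Xi_T+|x|+|y|-(x-y)^2/t_j^T. \tag{8.2}$$
By (K5), we may pass to a subsequence of any given sequence $T\to\infty$ and use Skorokhod's representation. We may then assume that, almost surely, $\Xi_T\to\Xi<\infty$ and $H_j^T\to\mathcal L(0,\cdot\,;t_j,\cdot)$ locally uniformly.

The variable $e^{\sigma_T\zeta_j^T}$ is the integral of $e^{\sigma_TH_j^T}$ against the rescaled product of $\nu_T$ and Lebesgue measure on $B^T_j$.

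*Lower bound.* Restrict the integral to a small open box around any $(y,x)$ with $\mathfrak f(y)>-\infty$ and $x\in U_j$. The profile bound for open sets gives $\liminf\zeta_j^T\ge\zeta_j$.

*Upper bound.* Cover $[-L,L]^2$ by small closed boxes. By the profile bound for compact sets and upper semicontinuity, this square contributes at most $e^{\sigma_T(\zeta_{j,L}+o(1))}$. Here $\zeta_{j,L}<\infty$ is the supremum defining $\zeta_j$, restricted to the square.

On the support of the product measure, one of $x$ and $y$ is bounded. So the quadratic term in (8.2) dominates both the linear terms and the growth allowed for $\nu_T$. Summing over unit squares, the complement of $[-L,L]^2$ contributes at most $e^{\sigma_T(\Xi_T-L)}$ when $L$ and $T$ are large. Therefore
$$\limsup\zeta_j^T\le\max(\zeta_{j,L},\,\Xi-L)<\infty.$$
Together with the lower bound, this shows that $\zeta_j$ is finite. Letting $L\to\infty$ gives $\zeta_j^T\to\zeta_j$. ∎

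In both proofs below, Proposition 5.4 is applied at the times $Tt_j$, with $T\max(1,t_1,\dots,t_m)$ in place of $T$.

*Proof of Theorem 1.5.* Let $\xi^T$ be the vector on the left side in the theorem. Fix $b\in\mathbb R^m$ and take
$$g_j=\exp\{-a_T-\gamma Tt_j-\sigma_Tb_j\}\,\mathbf 1_{B_j^T}.$$
For large $T$, the truncation in $B_j^T$ has no effect, since $U_j$ is bounded. On $B_j^T$,
$$\log g_j+\max_{0\le s\le Tt_j}\gamma s=-a_T-\min(\gamma,0)\,Tt_j-\sigma_Tb_j.$$
By (1.5), Proposition 5.4(i) applies for large $T$. It gives
$$\mathbb E\,\Pi_T(\xi^T-b)=\mathbb E\,\Pi_T(\zeta^T-b)+o(1),$$
where $\zeta^T$ is defined in Lemma 8.1 with $\nu_T=e^{-a_T}Z_0^{(T)}$ and $t^T_j=t_j$. The theorem follows from that lemma and (8.1). ∎

*Proof of Theorem 1.4.* By reflection, we may assume that $v\ge0$.

*Step 1.* By (5.3), with probability tending to one, no particle lies outside $[-T^2/4,T^2/4]$ at any of the times $Tt_j$. So we may replace $\ell_TU_j+[-1,1]$ by $B_j^T$ on the left side of (1.4). Call the resulting vector $\xi^T$.

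Let $F$ be the distribution function of the right side of (1.4), and let $b$ be a continuity point of $F$. Put
$$g_j(x)=\exp\{vx-\gamma_vTt_j-\sigma_Tb_j\}\,\mathbf 1_{vTt_j+B_j^T}(x).$$
Then $\exp(-\sum_jZ_{Tt_j}(g_j))=\Pi_T(\xi^T-b)$.

*Step 2.* Let $r=\lfloor\sqrt T\rfloor$. Since $\epsilon_vr/\omega(T)\to\infty$, Proposition 5.4(ii) applies and gives $\mathbb E|\Delta_r|\to0$. The events $\{Z_r\ne0\}\in\mathcal F_r$ decrease to $\mathcal S$. Therefore
$$\mathbb E\big[\Pi_T(\xi^T-b);\,\mathcal S\big]=\mathbb E\Big[\mathbb E\big[e^{-Z_r(G_r)}\mid\mathcal F_r\big];\,\mathcal S\Big]+o(1). \tag{8.3}$$

*Step 3.* Let $\nu_T$ be the image of the measure $e^{vy-\gamma_vr}Z_r(dy)$ under $y\mapsto y-vr$. By the shear and translation invariance in (K2), the conditional law of $Z_r(G_r)$ given $\mathcal F_r$ is the law of
$$\sum_je^{-\sigma_Tb_j-\gamma(Tt_j-r)}\int\nu_T(dy)\int_{B_j^T}\mathcal K(0,y;Tt_j-r,x)\,dx=\sum_je^{\sigma_T(\zeta_j^T-b_j)}.$$
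Here $\nu_T$ is held fixed, and $\zeta^T$ is as in Lemma 8.1 with $t_j^T=t_j-r/T$.

By Lemma 7.1 and Proposition 7.4, almost surely on $\mathcal S$ and for all large $T$,
$$\operatorname{supp}\nu_T\subset[-Cr,Cr],\qquad|\log\nu_T(\mathbb R)|\le C\omega(r).$$
Now $r=o(\ell_T)$ and $\omega(r)=o(\sigma_T)$. So, almost surely on $\mathcal S$, the family $(\nu_T)$ has the profile that equals $0$ at the origin and $-\infty$ elsewhere.

By Lemma 8.1 and (8.1), the inner expectation in (8.3) converges to $F(b)$ almost surely on $\mathcal S$. Dominated convergence gives
$$\mathbb E\big[\Pi_T(\xi^T-b)\mid\mathcal S\big]\to F(b).$$
By (8.1), this proves (1.4). ∎

## Appendix A. Proofs of Lemmas 3.1 and 5.1

*Proof of Lemma 3.1.* The first part follows the argument of [HS25, Lemma 3.1]. For $w\in(0,1]$, Jensen's inequality gives $\sum q_kw^k\ge w^{\sum kq_k}\ge w^2$. So $\Psi\ge0$ on $[0,1]$. Since $\Psi$ is continuous and $\Psi(2)\le0$, the number $z^*$ lies in $[1,2]$, $\Psi(z^*)=0$, and $\Psi\ge0$ on $[0,z^*]$. For $w\in[-1,0]$ and $k\ge0$ we have $w^k\ge w$, so $\Phi(z^*)\ge0$. The values at $0$ are immediate.

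For $z\in[0,1]$, the Bonferroni inequalities give
$$|(1-z)^k-1+kz|\le\min\{kz,(kz)^2\}\le(kz)^{1+\eta},$$
$$\Big|(1-z)^k-1+kz-\tbinom k2z^2\Big|\le\min\{(kz)^2,(kz)^3\}\le(kz)^{2+\eta}.$$
Under (1.2), $\beta_{\mathrm c}\big(\sum_k\binom k2q_k-1\big)=\kappa$. Summing over $k$ gives
$$|\Phi(z)+\lambda z|\le Cz^{1+\eta},\qquad|\Psi(z)-\kappa z^2|\le Cz^{2+\eta}.$$
Both bounds extend to $[0,2]$ because $\Phi$ and $\Psi$ are bounded there. Finally, $|\sqrt{\Psi(z)}-\sqrt\kappa z|\le|\Psi(z)-\kappa z^2|/(\sqrt\kappa z)$. ∎

*Proof of Lemma 5.1.* (i) We may replace $f$ by $f+\epsilon$ and let $\epsilon\downarrow0$ at the end, so assume that $\inf f>0$. For $0<s<t$,
$$\mathsf p_{t-s}(x-y)\,\mathsf p_s(y-y')=\mathsf p_t(x-y')\,\mathsf p_{s(t-s)/t}\Big(y-\tfrac stx-\tfrac{t-s}ty'\Big).$$
Minkowski's inequality therefore gives
$$\int\mathsf p_{t-s}(x-y)^2(P_sf(y))^2\,dy\le(P_tf(x))^2\big(s^{-1/2}+(t-s)^{-1/2}\big).$$
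For $\beta>0$, let
$$\alpha=\sup_{t\le h,\,x}\frac{e^{-\beta t}F_t(x)}{P_tf(x)}<\infty.$$
Insert $F_s\le\alpha e^{\beta s}P_sf$ into the hypothesis. Since
$$\int_0^te^{-2\beta(t-s)}\big(s^{-1/2}+(t-s)^{-1/2}\big)ds\le(2\pi/\beta)^{1/2},$$
we obtain
$$\alpha\le1+C_0\,\alpha\big(\beta^{-1}+(2\pi/\beta)^{1/4}\big).$$
For $\beta$ large, depending only on $C_0$, this gives $\alpha\le2$.

(ii) Write $\Sigma_1=\sum u_i$ and $\Sigma_2=\sum u_i^2$. For $u\in[0,2]$,
$$|1-u-e^{-u}|\le u^2/2,\qquad\max(|1-u|,e^{-u})\le e^{-(u-u^2)^+},\qquad(u-u^2)^+\le1/4.$$
Telescoping the product gives
$$\Big|\prod_i(1-u_i)-e^{-\Sigma_1}\Big|\le\Sigma_2\,e^{-(\Sigma_1-\Sigma_2)^+}.$$
Also $|e^{-\Sigma_1}-e^{-Y}|\le|\Sigma_1-Y|\,e^{-\min(\Sigma_1,Y)}$. Both $\Sigma_1-\Sigma_2$ and $\min(\Sigma_1,Y)$ are at least $Y-D$. Hence
$$\Big|\prod_i(1-u_i)-e^{-Y}\Big|\le\min\big\{2,\;De^{-(Y-D)^+}\big\}.$$
If $D\le Y/2$, this is at most $De^{-Y/2}\le2D/(1+Y)$. If $D>Y/2$, then $(1+Y)\min(2,D)\le D+2Y\le5D$. ∎
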